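\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,mathrsfs,paralist}
\usepackage[colorlinks]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\T{\mathbb T}
\def\bG{\mathbf G}
\def\bL{\mathbf L}
\def\bc{\mathbf c}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\fB{\mathfrak B}
\def\fS{\mathfrak S}
\def\sD{\mathscr D}
\def\vep{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Quantitative genericity of Arnold diffusion]{Quantitative analytic and Gevrey genericity of Arnold diffusion in \emph{a priori} unstable Hamiltonian systems}
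\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For convex \emph{a priori} unstable Hamiltonians with two and a half degrees of freedom, Chen and Cheng obtained Arnold diffusion for an open and dense set of small Gevrey perturbations. We prove a quantitative form of this theorem in every Gevrey space, the analytic ones included. To \emph{any} small perturbation one can add a potential of norm at most $\delta$ so that the resulting system, and every system within $\delta^7$ of it, diffuses in time at most $\delta^{-11}$. One potential serves all members of a finite-parameter family. As consequences, the perturbations without diffusion have infinite codimension in a full ball, and the diffusion time of a small Gaussian analytic perturbation has finite moments of all orders.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/\Z$. We work with time-periodic Hamiltonians $H(q,p,t)$ on $\T^2\times\R^2\times\T$, and write $q=(x,y)$, $p=(p_1,p_2)$. An orbit of $H$ is a solution of
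$$\dot q=\partial_pH,\qquad \dot p=-\partial_qH.$$

Arnold \cite{Ar} showed by an example that an arbitrarily small perturbation of an integrable system can move the actions by a quantity of order one, and he conjectured that this behaviour is typical. When the unperturbed system already has a normally hyperbolic invariant cylinder, it is called \emph{a priori} unstable. Two kinds of genericity theorems are known in this case.

In theorems of the first kind one fixes a function $H_1$ whose Melnikov potential is nondegenerate, and studies $H_0+\vep H_1$ for $\vep$ below a threshold which depends on $H_1$; see \cite{DLS,Tr}. Here the time of diffusion is well understood. Treschev \cite{Tr} obtained the bound $O(\vep^{-1}|\log\vep|)$ for generic smooth $H_1$, and Berti, Biasco and Bolle \cite{BBB} proved this bound and its optimality for a class of trigonometric polynomials. In the analytic category, Chen and de la Llave \cite{CL} found a drift of size independent of $\vep$, and observed that their condition on $H_1$ fails only in infinite codimension. Delshams and Zhang \cite{DZ} found a drift of any prescribed size. The recent preprint of Gulkanov \cite{Gu} on autonomous \emph{a priori} stable analytic systems also fixes a generic $H_1$ first, and gives no time estimate.

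Theorems of the second kind give diffusion on an open and dense subset of a whole ball of perturbations. They were proved in the $C^r$ topology by Cheng and Yan \cite{CY1,CY2}, using the variational method of Mather \cite{Ma93}; see also Bernard \cite{Be}. Chen and Cheng \cite{CC} proved such a theorem in the Gevrey spaces $\bG^{\alpha,\bL}$ with $\alpha>1$ and $\bL$ small. For analytic maps which already have a transverse homoclinic cylinder, there is a result of Gelfreich and Turaev \cite{GT}. These theorems do not estimate the time of diffusion or the size of the open set.

The present paper provides such estimates in the setting of \cite{CC}. We start from an arbitrary perturbation $H_1$ in the ball, allow a further change of size $\delta$, and ask how fast the system can be made to diffuse. Since $\delta$ may be much smaller than $H_1$, the Melnikov approximation around $H_0$ is of no help. The cylinder may carry critical circles and degenerate resonances of any order, and its stable and unstable manifolds may touch in any way. We show that the answer is nevertheless a fixed power of $1/\delta$.

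We use the Gevrey norms of Marco and Sauzin \cite{MS}. For $\alpha\geq1$, $\bL>0$ and a compact domain $\sD$, the Banach space $\bG^{\alpha,\bL}(\sD)$ consists of the smooth real functions with
$$\|f\|_{\alpha,\bL}=\sum_{k}\frac{\bL^{|k|\alpha}}{(k!)^\alpha}\|\partial^kf\|_{C^0(\sD)}<\infty .$$
For $\alpha=1$ its elements are real analytic.

\subsection{Setup and main results}
Let $H_0=h_1(p_1)+h_2(y,p_2)$ be of class $C^2$. Our hypotheses are those of \cite{CC}.
\begin{enumerate}[\bf(H1)]
\item $\partial_{pp}H_0$ is positive definite, and $H_0$ is superlinear in $p$.
\item The point $(y,p_2)=(0,0)$ is a hyperbolic equilibrium of $h_2$, and $y=0$ is the only maximum point of $h_2(\cdot,0)$ on $\T$.
\end{enumerate}
Fix $R>0$ and $s>0$. Perturbations are defined on $\sD=\T^2\times\{|p|\leq R_*\}\times\T$, where $R_*=R_*(H_0,R)$ is chosen in Section \ref{sec:pre} so that $\sD$ contains the orbits we construct. A \emph{potential} is a function of $(q,t)$ only.

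\begin{Def}
For $f\in C^2(\sD)$, the \emph{diffusion time} $\cT(f)\in[1,\infty]$ is the infimum of the numbers $T$ with the following property. For every sequence $(I_i)_{i\in\Z}$ in $[-R,R]$ there are an orbit of $H_0+f$ in $\sD$ and times $t_i$ such that
$$|p(t_i)-(I_i,0)|\leq s,\qquad 1\leq t_{i+1}-t_i\leq T\qquad(i\in\Z).$$
\end{Def}

Given $\vep_0>0$, we write $\cB=\{H_1\in C^3(\sD):\|H_1\|_{C^3}<\vep_0\}$.

\begin{The}\label{thm:main}
Let $\alpha\geq1$ and $\bL>0$. There is $\vep_0=\vep_0(H_0,R,s,\alpha,\bL)>0$, and for each $N\in\N$ there is $\delta_0>0$, such that the following holds for $0<\delta<\delta_0$. Let $\cK\subset\cB$ be any set which can be covered by at most $\delta^{-N}$ balls of radius $\delta^7$ in $C^2(\sD)$. Then there is a trigonometric polynomial $V(q,t)$, of degree at most $\log(1/\delta)$ in each variable, such that $\|V\|_{\alpha,\bL}\leq\delta$ and
$$\cT(H_1+V+W)\leq\delta^{-11}\qquad\text{for all } H_1\in\cK \text{ and all } \|W\|_{C^2}\leq\delta^7 .$$
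\end{The}

The set $\cK$ may be a single perturbation, or a compact Lipschitz family with finitely many parameters. The exponents $7$ and $11$ do not depend on the number of parameters.

Now let $\mathfrak E$ be either $\bG^{\alpha,\bL}(\sD)$ or the space of potentials $\bG^{\alpha,\bL}(\T^2\times\T)$. The set $\fB=\cB\cap\mathfrak E$ is a convex open neighborhood of $0$ in $\mathfrak E$. Let $\fS$ consist of those $H_1\in\fB$ which have a $C^2$ neighborhood where $\cT$ is bounded. The complement of $\fS$ has infinite codimension in the following sense.

\begin{The}\label{thm:codim}
Let $\alpha\geq1$, $\bL>0$, and let $\vep_0$ be as above. For every compact metric space $Q$, the continuous maps $Q\to\fB$ with all their values in $\fS$ form an open and dense subset of $C^0(Q,\fB)$. In particular $\fS$ is open, dense and path connected in $\fB$, and all its homotopy groups vanish.
\end{The}

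When $Q$ is a point, this gives the two main theorems of \cite{CC}, without the restrictions $\alpha>1$ and $\bL\leq\bL_0$.

There is also a probabilistic statement. For $A\geq1$ put
$$G(q,t)=\sum_{k\in\Z^3}e^{-A|k|}\Big(g_k\cos2\pi\langle k,(q,t)\rangle+g_k'\sin2\pi\langle k,(q,t)\rangle\Big),$$
where $|k|=|k_1|+|k_2|+|k_3|$ and the $g_k,g'_k$ are independent standard Gaussian variables. Almost surely $G$ is analytic.

\begin{The}\label{thm:gauss}
There are $\vep_0=\vep_0(H_0,R,s,A)>0$ and constants $C_N$ such that the following holds for every $H_1\in\cB$.
\begin{enumerate}[\rm(1)]
\item For all $N\in\N$ and $0<\delta\leq\vep\leq1$,
$$\mathbb P\big\{H_1+\vep G\in\cB,\ \ \cT(H_1+\vep G)>\delta^{-11}\big\}\leq C_N\delta^N .$$
\item Almost surely there is $C<\infty$ such that $\cT(H_1+\vep G)\leq C\vep^{-11}$ for \emph{every} $\vep\in(0,1]$ with $H_1+\vep G\in\cB$.
\end{enumerate}
\end{The}

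\begin{Rem}[Sharpness]
A power of $1/\delta$ is needed in Theorem \ref{thm:main}. If $H_1$ does not depend on $x$ and $\|V\|_{\alpha,\bL}\leq\delta$, then $|\dot p_1|\leq C\delta$, so $\cT(H_1+V)\geq1/(C\delta)$ when $s<R$. The best exponent therefore lies between $1$ and $11$. We expect that every exponent greater than $1$ works, but we have not proved it. Our proof is also limited to one rotator, because Lemma \ref{lem:three} uses the topology of a surface.
\end{Rem}

\begin{Rem}[The domain]
In \cite{CC} the perturbation is prescribed on a smaller ball of momenta and is modified freely outside it. To recover that formulation, apply our results after a linear extension to $\sD$ which is bounded in $C^3$ and leaves potentials unchanged.
\end{Rem}

\subsection{Outline of this paper}
As in \cite{Ma93,Bes,CY1,Be}, we change the cohomology class of a minimizing orbit while it makes a homoclinic excursion. We join the excursions by means of Bernard's pseudographs \cite{Be}. This works when the set of places where an excursion can occur has small connected components. In \cite{CC} that set is studied after a Baire argument has made the Aubry class unique. We do not know how to make this step quantitative, since a Gevrey potential may barely distinguish two long periodic orbits.

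We therefore keep all approximate weak KAM solutions of a given class, and study the union of their almost calibrated orbits. The main observation is that, near the cylinder, this union has at most two branches over each point, however many solutions there are. It is thus two-dimensional at small scales. A random potential then puts the incoming and outgoing unions in general position, except with a probability smaller than any power of $\delta$. This leaves room for a union bound over all classes and all members of $\cK$. The idea of removing a finite-dimensional family of obstructions by using many parameters goes back to \cite{Mo,CY1}.

Section \ref{sec:pre} collects the facts we need about minimizers. Section \ref{sec:rays} proves the two-branch property. Section \ref{sec:mech} constructs diffusing orbits with a time estimate. Section \ref{sec:pot} prepares the potentials, and Section \ref{sec:proof} completes the proofs.

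\section{Preliminaries: minimizing orbits}\label{sec:pre}

We normalize $h_2(0,0)=0$, and write $|y|$ for the distance from $y\in\T$ to $0$. For $y\neq0$ the equation $h_2(y,\cdot)=0$ has two roots $\sigma^-(y)<0<\sigma^+(y)$. They extend continuously by $\sigma^\pm(0)=0$. Fix $\vartheta\in(0,1)$ such that
\begin{equation}\label{eq:b}
(1-\vartheta)\int_0^1\sigma^+<\min\Big\{\int_0^{1/2}|\sigma^-|,\ \int_{1/2}^1|\sigma^-|\Big\},
\end{equation}
and put $b=\vartheta\int_0^1\sigma^+$. We only use the cohomology classes $\bc=(c,b)$ with $|c|\leq R$. This choice of $b$ will select the upper separatrix, so that no covering space is needed.

\subsection{The action}
Let $H$ be a Tonelli Hamiltonian with Lagrangian $L$, and let $a(c)$ be the value of Mather's $\alpha$-function at $\bc$. Put
$$L_c=L-\bc\cdot v+a(c),\qquad \cA_c^{t,t'}(q,q')=\min\int_t^{t'}L_c(\gamma,\dot\gamma,\cdot),$$
where the minimum is over absolutely continuous curves in $\T^2$ from $q$ to $q'$. A minimizing curve is called a \emph{$c$-minimizer}. It is the projection of an orbit, with momentum $p=\partial_vL$.

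Suppose that $|H-H_0|\leq1$ and $|\partial_tH|\leq1$. On a unit interval the action of a minimizer is bounded. Hence its speed, its momentum and its energy are bounded at some time, and $|dH/dt|\leq1$ bounds them at all times. So there is $R_*=R_*(H_0,R)$ such that $|p|<R_*$ along all $c$-minimizers of duration at least $1$. This fixes the domain $\sD$.

Let $\cH$ be the set of Hamiltonians $H_0+f$ on $\T^2\times\R^2\times\T$ such that $\|f\|_{C^2}\leq\vep_1$ and $f$ is independent of $p$ for $|p|\geq R_*+1$. For small $\vep_1$ they are Tonelli and satisfy the two bounds above. We use the following standard facts; see \cite{Ma91,Ma93,Be}. They hold for $H\in\cH$, $|c|\leq R$ and $t'-t\geq1$, with uniform constants.
\begin{enumerate}[\rm({A}1)]
\item $\cA_c^{t,t'}(q,q')$ is continuous, and is semiconcave with linear modulus in $(q,q')$.
\item $|\cA_c^{t,t'}|\leq C$, and $a(c)$ is bounded and Lipschitz.
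\item If a minimizer has momenta $p,p'$ and energies $E,E'$ at its ends, then
$$(\bc-p,\ E-a(c),\ p'-\bc,\ a(c)-E')$$
is a superdifferential of $\cA_c$ at $(q,t,q',t')$.
\end{enumerate}
The uniformity in (A1) comes from the bound on $|p|$. It implies the uniformity in (A2), because $\min\cA_c^{0,n}\leq0\leq\max\cA_c^{0,n}$ for all integers $n\geq1$.

\begin{Lem}[Location of minimizers]\label{lem:loc}
For every $r>0$ there is $m_0$ such that, if $\vep_1$ is small enough, every $c$-minimizer of every $H\in\cH$ has the following properties.
\begin{enumerate}[\rm(1)]
\item If it is defined on $[t-m_0,t+m_0]$, then $|p_1(t)-c|+|p_2(t)|+|y(t)|<r$.
\item If it is defined on $[t-m_0,t]$ or on $[t,t+m_0]$, and $y(t)=\frac12$, then $|p_1(t)-c|+|p_2(t)-\sigma^+(\frac12)|<r$.
\end{enumerate}
\end{Lem}

\begin{proof}
Limits of minimizers are minimizers. By compactness it suffices to show that the left-hand sides vanish for minimizers of $H_0$ defined on a line or on a half-line, respectively. The two components then minimize separately. In the first one $p_1$ is constant, and (A2) forces $p_1=c$.

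Let $l_2$ be the Lagrangian of $h_2$. The second component minimizes the action of $\tilde l=l_2(y,v)-\vartheta\sigma^+(y)v$, which differs from $l_2-bv$ by an exact form. We have $\tilde l\geq-h_2(y,\vartheta\sigma^+(y))\geq0$, and $\tilde l$ vanishes only at $(0,0)$. Any two points can be joined through $y=0$ with bounded action. So the total action is finite, and the orbit tends to the equilibrium at each infinite end. It is therefore the equilibrium or a part of a separatrix $p_2=\sigma^\pm(y)$.

A complete separatrix has positive action, while two points near $0$ can be joined with action near $0$. So it is not minimizing, which proves (1). The upper half-separatrix ending at $\frac12$ has action $(1-\vartheta)\int_0^{1/2}\sigma^+$, and the lower one has action at least $\int_{1/2}^1|\sigma^-|$. One can pass from one to the other near the equilibrium at an arbitrarily small cost. By \eqref{eq:b} the lower one is not minimizing. The half-separatrices starting at $\frac12$ are compared in the same way.
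\end{proof}

\subsection{Choice of the constants}\label{sub:const}
Fix $A\geq1$ and $\eta=10^{-3}$. Let $\pm\lambda$, with $\lambda>0$, be the exponents of the hyperbolic equilibrium. Choose $r\in(0,s)$ so small that
\begin{equation}\label{eq:r}
(3\pi r)^2\leq e^{-4200A}.
\end{equation}
The proof of Lemma \ref{lem:cone} imposes one more bound on $r$, which depends only on $H_0$. Next choose an integer $m\geq2$ such that Lemma \ref{lem:loc}(1) holds with $m_0=m-1$.

For $r_1>0$ let
$$\cP=\{p:\ |p_1|\leq R+r_1,\ |p_2-\sigma^+(\tfrac12)|\leq r_1\}.$$
An orbit of $H\in\cH$ on $[-m,m]$ is a \emph{crossing orbit} if $y(\tau)=\frac12$ and $p(\tau)\in\cP$ for some $\tau\in[0,1]$. Its \emph{crossing point} is $(x(\tau),\tau)\in\T^2$. We take $r_1$ and $\vep_1$ so small that crossing orbits are close to the upper separatrix, and hence satisfy
\begin{equation}\label{eq:cross}
0<y<1,\qquad \dot y\geq 1/C\qquad\text{on }[-m,m].
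\end{equation}
So $\tau$ is unique, and the crossing point is a Lipschitz function of the state at time $-m$. We also require Lemma \ref{lem:loc}(2) with $r_1$ in place of $r$, for some larger $m_0$.

The number $\vep_1$ is decreased once more in Section \ref{sec:rays}; this does not affect constants already obtained. Finally, let $f\mapsto\tilde f$ be a bounded linear extension from $C^2(\sD)$ to $C^2$ functions supported in $\{|p|\leq R_*+1\}$. We choose $\vep_0$ so that $\|f\|_{C^3}\leq2\vep_0$ implies $\|\tilde f\|_{C^2}\leq\vep_1/2$.

The letter $C$ denotes constants which depend on $H_0,R,s,A$, and from Section \ref{sec:pot} on also on the integer $N$. They do not depend on $H$, on $c$, or on the small parameters $\rho$ and $\delta$.

\section{Almost calibrated orbits near the cylinder}\label{sec:rays}

Let $\rho>0$ be small, and put
\begin{equation}\label{eq:scales}
\kappa=\rho^3,\qquad \bar\rho=\rho^{1-\eta},\qquad \ell=\lceil1/\rho\rceil,\qquad j=\big\lceil\tfrac2\lambda\log\tfrac1\rho\big\rceil .
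\end{equation}
Define a strip and a neighborhood of the cylinder by
$$S=\{q:|y|\leq2r\},\qquad \cN=\{(q,p):|y|\leq r,\ |p_2|\leq r,\ |p_1|\leq R+r\}.$$
Let $K$ be such that $|\partial_pH|\leq K-1$ on $\cN$ for all $H\in\cH$. A Lipschitz curve in $S$ with speed at most $K$ is called \emph{admissible}.

In this section we fix $H_*\in\cH$, with Lagrangian $L_*$, and a \emph{label} $(c_*,a_*)\in[-R,R]\times\R$. Put $L^*=L_*-(c_*,b)\cdot v+a_*$. For a function $w:S\times\T\to\R$, the \emph{defect} of an admissible curve $\gamma:[t,t']\to S$ is
$$\df_w(\gamma)=\int_t^{t'}L^*(\gamma,\dot\gamma,\cdot)-w(\gamma(t'),t')+w(\gamma(t),t).$$
We call $w$ \emph{dominated} if all these defects are nonnegative. No regularity of $w$ is assumed. The defect is additive, so for dominated $w$ it can only decrease when a curve is restricted.

\begin{Def}\label{def:ray}
A \emph{backward ray} is an orbit $\zeta=(\gamma,p):[-\ell,0]\to\cN$ of some $H\in\cH$ with $\|H-H_*\|_{C^1(S\times\R^2\times\T)}\leq\kappa$, such that
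$$\df_w(\gamma)\leq(4K+18)\rho^2$$
for some dominated $w$. \emph{Forward rays} are defined in the same way on $[0,\ell]$. We write $X^-$ and $X^+$ for the sets of states $\zeta(0)$ of backward and forward rays.
\end{Def}

Both $H$ and $w$ may change from one ray to another. Thus $X^\pm$ depend only on $H_*$, $\rho$ and the label.

\begin{Pro}\label{pro:cover}
For every ball $B\subset\T^2\times\R^2$ of radius $d\geq\bar\rho$, each of the sets $X^\pm\cap B$ can be covered by $C(d/\rho)^2$ balls of radius $C\bar\rho$. The constant does not depend on $H_*$ or on the label.
\end{Pro}

The two cases are exchanged by reversing time, and the value of $b$ plays no role here. So we treat backward rays, and call them rays. To compare two rays we write $\Delta(t)=\zeta(t)-\zeta'(t+k)$, where $k\in\Z$ and $\Delta x$ is lifted to $\R$. Let $\Delta^u,\Delta^s$ be the components of $(\Delta y,\Delta p_2)$ along the unstable and stable directions of the equilibrium of $h_2$.

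\begin{Lem}\label{lem:cone}
Let $\theta\in(0,1)$. If $\vep_1$ is small enough, any two rays satisfy the following.
\begin{enumerate}[\rm(1)]
\item If $t,t+k\in[-\ell+j,-j]$, then $|\Delta y|\leq\theta(|\Delta x|+|\Delta p_1|)+C\rho$ at time $t$.
\item If $k=0$, then
$$|\Delta(-j)|\leq C\big(\rho+\rho^{-\eta}|\Delta(0)|\big),\qquad |\Delta(0)|\leq C\big(\rho+|\Delta^u(0)|+\rho^{-\eta}|\Delta(-j)|\big).$$
\end{enumerate}
\end{Lem}

\begin{proof}
For small $\omega>0$ put
$$M_c=\theta\big(|\Delta p_1|+\omega|\Delta x|\big)+\kappa/\omega,\qquad M_u=|\Delta^u|,\qquad M_s=|\Delta^s|,$$
and let $M$ be the largest of the three. Both rays solve the equations of $H_*$ up to an error $O(\kappa)$, and $H_0$ is uncoupled. Hence, almost everywhere,
$$|\dot M_c|+|\dot M_u-\lambda M_u|+|\dot M_s+\lambda M_s|\leq\Big(o(1)+C\omega+\frac{C\vep_1}{\theta\omega}\Big)M .$$
The term $o(1)$ comes from the nonlinear part of the vector field of $h_2$, and tends to $0$ with $r$. We choose $r$, then $\omega$, then $\vep_1$, so that the right-hand side is at most $\mu M$ with $\mu=\eta\lambda/2$.

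Suppose that $M_u=M$ at some time. Near that time $\dot M_u>\max(\dot M_c,\dot M_s)$. So the equality persists at all later times, and $\dot M\geq\lambda M/2$ there. Since $M_u$ is bounded, we get $M\leq Ce^{-\lambda j/2}\leq C\rho$ at the initial time, provided both rays continue for a time $j$. The same holds for $M_s$ in the past. In the situation of (1) we thus have $M=M_c$ or $M\leq C\rho$. This proves (1), after dividing $\theta$ by a constant.

For (2), note that $M$ is comparable to $|\Delta|+\kappa$, and that $e^{\mu j}\leq C\rho^{-\eta}$. If $M_s=M$ at time $-j$, then $M(-j)\leq C\rho$. Otherwise $M_s<M$ on $[-j,0]$, so $\dot M\geq-\mu M$ there. This gives the first inequality. Likewise, either $M(0)=M_u(0)$, or $M_u<M$ on $[-j,0]$ and $\dot M\leq\mu M$ there. This gives the second.
\end{proof}

The next lemma is a version with errors of the usual proof of Mather's graph theorem \cite{Ma91,Be}.

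\begin{Lem}\label{lem:graph}
Let $w$ be any dominated function, let $(\gamma,p)$ be a ray, and put $P=p-(c_*,b)$. For $t\in[-\ell+1,-1]$ and $|z|\leq r$,
\begin{equation}\label{eq:exp}
\begin{aligned}
w(\gamma(t)+z,t)-w(\gamma(t),t)&\leq P(t)\cdot z+C|z|^2+\df_w(\gamma|_{[t-1,t]})+2\kappa,\\
w(\gamma(t)+z,t)-w(\gamma(t),t)&\geq P(t)\cdot z-C|z|^2-\df_w(\gamma|_{[t,t+1]})-2\kappa .
\end{aligned}
\end{equation}
If $(\gamma',p')$ is a ray and $t'\in[-\ell+1,-1]$ satisfies $t'-t\in\Z$, then
\begin{equation}\label{eq:graph}
|p(t)-p'(t')|^2\leq C\Big(|\gamma(t)-\gamma'(t')|^2+\df_w(\gamma|_{[t-1,t]})+\df_w(\gamma'|_{[t'-1,t'+1]})+\kappa\Big).
\end{equation}
\end{Lem}

\begin{proof}
The curve $\gamma_z(\tau)=\gamma(\tau)+(\tau-t+1)z$ is admissible on $[t-1,t]$. The curve $\gamma$ solves the Euler--Lagrange equation of a Lagrangian which differs from $L_*$ by at most $\kappa$ over $S$. Taylor's formula for that Lagrangian gives
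\begin{equation}\label{eq:deform}
\int_{\gamma_z}L^*\leq\int_{\gamma|_{[t-1,t]}}L^*+P(t)\cdot z+C|z|^2+2\kappa .
\end{equation}
The first inequality in \eqref{eq:exp} now follows from $\df_w(\gamma_z)\geq0$. The second follows by deforming $\gamma|_{[t,t+1]}$.

Let $d^2$ be the sum in parentheses in \eqref{eq:graph}. The momenta are bounded, so we may assume $d\leq r/2$. Let $q=\gamma(t)$ and $|z|=d$. The two inequalities \eqref{eq:exp} at $\gamma'(t')$ give $w(q+z,t)-w(q,t)\geq P'(t')\cdot z-Cd^2$. The first one at $q$ bounds the same difference above by $P(t)\cdot z+Cd^2$. Taking $z$ in the direction of $P'(t')-P(t)$ proves \eqref{eq:graph}.
\end{proof}

We combine the two lemmas as follows. In the situation of Lemma \ref{lem:cone}(1), if $\theta C_1\leq\frac12$, then
\begin{equation}\label{eq:absorb}
|\Delta x|\leq C\rho\ \text{ and }\ |\Delta p|\leq C_1|\Delta q|+C\rho\quad\Longrightarrow\quad|\Delta|\leq C\rho .
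\end{equation}
In each use below, $C_1$ depends only on the constants of Lemma \ref{lem:graph}, which do not involve $\theta$. We fix $\theta$ accordingly. We also take it so small that $|\Delta x|\leq C\rho$ alone implies $|\Delta q|\leq r$ for small $\rho$. This fixes $\vep_1$.

\begin{Lem}[At most two branches]\label{lem:three}
Let $\zeta_1,\zeta_2,\zeta_3$ be rays whose $x$-coordinates at time $-j$ lie in an arc of length $\rho$. Then $|\zeta_i(-j)-\zeta_k(-j)|\leq C\rho$ for some $i\neq k$.
\end{Lem}

\begin{proof}
Let $\gamma_i=(x_i,y_i)$ be the projection of $\zeta_i$, let $P_i$ be its shifted momentum as in Lemma \ref{lem:graph}, and let $w_i$ be its dominated function.

\textbf{Step 1: each ray contains a loop of small action.} By the pigeonhole principle there are even integers $t_i^-<t_i^+$ in $[-\ell+j,-j-1]$ with $|x_i(t_i^-)-x_i(t_i^+)|\leq C\rho$. By \eqref{eq:graph} for $w_i$ and \eqref{eq:absorb}, the states at these two times are $C\rho$-close. By Gronwall's inequality the same holds at the times $t_i^-+n$ and $t_i^++n$, for $n=-1,0,1,2$.

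For each such $n$, close up $\gamma_i|_{[t_i^-+n,\,t_i^++n]}$ by deforming its last unit piece as in \eqref{eq:deform}, with $z=\gamma_i(t_i^-+n)-\gamma_i(t_i^++n)$. The action of the closed curve is at most
$$w_i(\gamma_i(t_i^++n),0)-w_i(\gamma_i(t_i^-+n),0)+P_i(t_i^++n)\cdot z+C\rho^2 .$$
By the second inequality in \eqref{eq:exp}, this is at most $C\rho^2$. The defect of a closed curve of integer duration equals its action, whatever the function $w$. The undeformed parts of our four curves cover the time interval $[t_i^--1,t_i^++1]$. Therefore
\begin{equation}\label{eq:loop}
\df_w\big(\gamma_i|_{[t_i^--1,\,t_i^++1]}\big)\leq C\rho^2\qquad\text{for \emph{every} dominated } w .
\end{equation}

\textbf{Step 2: one ray meets the loop of another.} We project to the torus with coordinates $(x,t)$. Let $\Gamma_i$ be the graph of $x_i$ over $[t_i^-,t_i^+]$, closed by a segment of length at most $C\rho$ in $\{t=0\}$. It is homologically nontrivial. Let $Y_i$ be the union of $\Gamma_i$, the graph of $x_i$ over $[t_i^-,-j]$, and the short segment in $\{t=0\}$ from $(x_i(-j),0)$ to $o=(x_1(-j),0)$. The set $Y_i$ is compact and connected, and contains $o$.

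We claim that $Y_k\cap\Gamma_i\neq\emptyset$ for some $i\neq k$. Suppose not. Approximate $\Gamma_i$ by a polygon in general position, and split it into simple cycles. One of them, $\Gamma_i'$, is homologically nontrivial. For a fine enough approximation the curves $\Gamma'_i$ are disjoint and miss $o$. Moreover each $\Gamma_k'$ can be joined to $o$, near $Y_k$, without meeting the other two. But these three curves cut the torus into three annuli. The annulus containing $o$ is bounded by two of them, which separate $o$ from the third. This proves the claim.

So there are $i\neq k$ and times $t\in[t_k^-,-j]$, $t'\in[t_i^-,t_i^+]$ with $t-t'\in\Z$ and $|x_k(t)-x_i(t')|\leq C\rho$. By \eqref{eq:loop} we may use \eqref{eq:graph} for $w_k$, and \eqref{eq:absorb} gives $|\gamma_k(t)-\gamma_i(t')|\leq C\rho$. Put $\phi=w_i-w_k$. By \eqref{eq:loop} and \eqref{eq:exp}, the functions $w_i$ and $w_k$ have the same linear term at $\gamma_i(t')$. Hence
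\begin{equation}\label{eq:phi}
\phi(\gamma_k(t),t)=\phi(\gamma_i(t'),t')+O(\rho^2).
\end{equation}

\textbf{Step 3: these two rays are close at time $-j$.} Put $q_i=\gamma_i(-j)$, $q_k=\gamma_k(-j)$ and $D=\df_{w_k}(\gamma_i|_{[-j-1,-j]})$. The increment of $\phi$ along any admissible curve equals $\df_{w_k}-\df_{w_i}$. Since $t'\leq-j-1$, we get
$$\phi(q_i,0)-\phi(\gamma_i(t'),t')\geq D-C\rho^2,\qquad \phi(q_k,0)-\phi(\gamma_k(t),t)\leq C\rho^2 .$$
Write $(\Delta q,\Delta p)=\zeta_i(-j)-\zeta_k(-j)$. We use \eqref{eq:phi}, and then expand $w_i$ at $q_i$ and $w_k$ at $q_k$ by \eqref{eq:exp}:
$$D\leq\phi(q_i,0)-\phi(q_k,0)+C\rho^2\leq|\Delta p||\Delta q|+C|\Delta q|^2+C\rho^2 .$$
On the other hand, \eqref{eq:graph} for $w_k$ gives $|\Delta p|^2\leq C(|\Delta q|^2+D+\rho^2)$. Together these yield $|\Delta p|\leq C_1|\Delta q|+C\rho$, and \eqref{eq:absorb} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:cover}]
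Consider the rays which end in $B$. By Lemma \ref{lem:cone}(2), their coordinates $x(-j)$ lie in at most $Cd\rho^{-1-\eta}$ arcs of length $\rho$. By Lemma \ref{lem:three}, the states $\zeta(-j)$ over each arc lie in two balls of radius $C\rho$. The unstable coordinates of the states $\zeta(0)$ lie in at most $Cd/\bar\rho$ intervals of length $\bar\rho$. Group the rays according to the ball and the interval. There are at most $Cd^2\rho^{-2}$ groups. By Lemma \ref{lem:cone}(2), the states $\zeta(0)$ in one group are within $C\bar\rho$ of each other.
\end{proof}

\section{Variational mechanism with a time estimate}\label{sec:mech}

Let $H\in\cH$, and keep the notation \eqref{eq:scales}. We say that a curve $\gamma$ of duration $2\ell$ is \emph{almost $c$-calibrated} if there is $w:\T^2\times\T\to\R$ such that the quantity
\begin{equation}\label{eq:cdef}
\int_t^{t'}(L_c+\kappa)(\xi,\dot\xi,\cdot)-w(\xi(t'),t')+w(\xi(t),t)
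\end{equation}
is nonnegative for all curves $\xi:[t,t']\to\T^2$, and is at most $6\kappa\ell$ for $\xi=\gamma$.

\begin{Def}\label{def:pass}
Let $c,c'\in[-R,R]$. A \emph{passage} at $z=(x,\tau)\in\R^2$ is a curve $\gamma:[\tau-2\ell,\tau+2\ell]\to\T^2$ with $\gamma(\tau)=(x,\frac12)$ such that:
\begin{enumerate}[(1)]
\item its first half is an almost $c$-calibrated $c$-minimizer;
\item its second half is an almost $c'$-calibrated $c'$-minimizer;
\item the momenta $p^-$ and $p^+$ of the two halves at time $\tau$ satisfy $|p^+-p^-|\leq\rho$.
\end{enumerate}
Let $Z(c,c')\subset\R^2$ be the set of points at which there is a passage. It is $\Z^2$-invariant. We call $H$ \emph{$\rho$-split} if, for all $c$ and $c'$, every connected component of the open $\rho$-neighborhood of $Z(c,c')$ has diameter less than $\frac14$.
\end{Def}

This condition takes the place of the total disconnectedness used in \cite{CY1,CC}.

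\begin{The}\label{thm:mech}
Let $\rho$ be small and let $H\in\cH$ be $\rho$-split. Then $\cT\big((H-H_0)|_{\sD}\big)\leq C\rho^{-5}$.
\end{The}

For a semiconcave function $u:\T^2\to\R$, the pseudograph $\cG(c,u)$ is the set of points $(q,\bc+du(q))$, where $q$ ranges over the points of differentiability of $u$. It is not empty.

\begin{Lem}\label{lem:step}
There is a constant $\beta_0>0$ with the following property. Let $\rho$ be small, let $H\in\cH$ be $\rho$-split, and let $|c-c'|\leq\beta_0\rho^2$. For every semiconcave $u$ there is a semiconcave $u'$ such that each point of $\cG(c',u')$ is reached, at an integer time $k\in[2m,C\rho^{-3}]$, by an orbit which starts in $\cG(c,u)$ at time $0$. This orbit lies in $\sD$ and satisfies $|p(m)-(c,0)|\leq s$.
\end{Lem}

\begin{proof}
\textbf{Step 1: the variational problem.} Let $Z=Z(c,c')$. In each component $O$ of its open $\rho$-neighborhood choose a point $z_O$, equivariantly under $\Z^2$. This is possible because the components are bounded. Put
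$$\chi(z)=\min\{1,\max\{0,2-2\dist(z,Z)/\rho\}\}.$$
Define $\nu(z)=z+\chi(z)(z_O-z)$ on each $O$, and $\nu(z)=z$ elsewhere. Then $\nu=(\nu_1,\nu_2)$ commutes with integer translations, satisfies $|\nu(z)-z|\leq\frac14$, and is constant near each point of $Z$. It is $C/\rho$-Lipschitz, because a segment which leaves a component meets $\{\chi=0\}$.

We may assume $\min u=0$. For $t\geq1$ put $U(q,t)=\min_{q_0}\big(u(q_0)+\cA_c^{0,t}(q_0,q)\big)$. By (A2), $|U|\leq C$. Let $T$ be a large integer. For $q'\in\T^2$, $z=(x,\tau)$ with $\tau\geq1$, and integers $k\geq\tau+1$, define
\begin{align*}
F(z,k,q')&=U\big((x,\tfrac12),\tau\big)+\cA_{c'}^{\tau,k}\big((x,\tfrac12),q'\big)+g(z,k),\\
g(z,k)&=(c'-c)(\nu_1(z)-x)-(a(c')-a(c))(\nu_2(z)-\tau)\\
&\qquad+\kappa|\nu_2(z)-T|+\kappa|k-\nu_2(z)-T| .
\end{align*}
The function $F$ is continuous, periodic in $x$ and coercive in $(\tau,k)$. Put $u'(q')=\min_{z,k}F(z,k,q')$. By (A1), $u'$ is semiconcave.

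Fix $q'$ and a minimum point $(z,k)$. Comparison with $\tau=T$, $k=2T$ shows that
$$\kappa|\tau-T|+\kappa|k-\tau-T|\leq C_2,$$
where $C_2\geq1$ does not depend on $T$. Take $T=\lceil2C_2/\kappa\rceil$. Then $\tau$ and $k-\tau$ lie in $[T/2,3T/2]$, and in particular exceed $2\ell+1$. Let $\gamma:[0,k]\to\T^2$ be made of minimizers which realize the first two terms of $F$, and put $q=\gamma(\tau)$.

\textbf{Step 2: the curve is almost calibrated on both sides of $\tau$.} Define
\begin{align*}
w^-(\cdot,t)&=\min\big\{U(\cdot,t')+\kappa|t'-T| :\ t'\geq1,\ t'-t\in\Z\big\},\\
w^+(\cdot,t)&=-\min\big\{\cA_{c'}^{t,k'}(\cdot,q')+\kappa|k'-t-T| :\ k'\in\Z,\ k'\geq t+1\big\}.
\end{align*}
Both functions are $1$-periodic in $t$. The penalties are $\kappa$-Lipschitz in time. So concatenation of curves shows that \eqref{eq:cdef} is always nonnegative for $w^-$ with the class $c$, and for $w^+$ with the class $c'$.

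Adding the same integer to $\tau$ and $k$ changes only the terms $U$ and $\kappa|\nu_2-T|$ of $F$. Minimality therefore gives $U(q,\tau)+\kappa|\tau-T|\leq w^-(q,\tau)+\kappa$. For $t=\tau-2\ell$ we also have
$$w^-(\gamma(t),t)\leq U(\gamma(t),t)+\kappa|t-T|\leq U(q,\tau)-\int_t^\tau L_c+\kappa|\tau-T|+2\kappa\ell .$$
So for $\gamma|_{[t,\tau]}$ and $w^-$ the quantity \eqref{eq:cdef} is at most $4\kappa\ell+\kappa\leq6\kappa\ell$.

In the same way, varying $k$ alone gives $\cA_{c'}^{\tau,k}(q,q')+\kappa|k-\tau-T|\leq-w^+(q,\tau)+\kappa$. For $t=\tau+2\ell$ we have
$$-w^+(\gamma(t),t)\leq\cA_{c'}^{\tau,k}(q,q')-\int_\tau^tL_{c'}+\kappa|k-\tau-T|+2\kappa\ell .$$
Thus conditions (1) and (2) of Definition \ref{def:pass} hold.

\textbf{Step 3: the curve has no corner.} Let $E^\pm=H(q,p^\pm,\tau)$. By (A3), the function $F-g$ has at $z$ the superdifferential
$$\Xi=\big(p_1^--p_1^++c'-c,\ \ E^+-E^--a(c')+a(c)\big).$$
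Since $z$ is an interior minimum point, $|\Xi|$ is at most the Lipschitz constant of $g$ in $z$. Hence
$$|p_1^+-p_1^-|+|E^+-E^-|\leq C(|c-c'|+\kappa)/\rho\leq C(\beta_0\rho+\rho^2).$$
By Lemma \ref{lem:loc}(2), both $p^-$ and $p^+$ lie in $\cP$. By \eqref{eq:cross}, the map $p\mapsto(p_1,H(q,p,\tau))$ is bi-Lipschitz on $\cP$. So $|p^+-p^-|\leq\rho$ if $\beta_0$ and $\rho$ are small.

We have found a passage at $z$, so $z\in Z$. Then $\nu$ is constant near $z$, and $g$ is differentiable there with gradient $(c-c',\,a(c')-a(c))$. The condition $\Xi+\nabla g=0$ reads $p_1^+=p_1^-$ and $E^+=E^-$. Hence $p^+=p^-$, and $\gamma$ is the projection of an orbit, which lies in $\sD$.

The point $\gamma(0)$ minimizes the sum of the semiconcave functions $u$ and $\cA_c^{0,\tau}(\cdot,q)$. So $u$ is differentiable there, and $p(0)=\bc+du(\gamma(0))$ by (A3). If $u'$ is differentiable at $q'$, then (A3) also gives $p(k)=\bc'+du'(q')$. The estimate on $p(m)$ is Lemma \ref{lem:loc}(1).
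\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mech}]
Consider first a finite sequence $(I_i)$. Join each term to the next by at least one and at most $C\rho^{-2}$ steps of size at most $\beta_0\rho^2$, and add a last step of size $0$. Starting from $u=0$, apply Lemma \ref{lem:step} at each step. Take a point of the last pseudograph and follow its orbit backwards. This orbit meets all the earlier pseudographs at integer times. It makes the required visits, at intervals between $1$ and $C\rho^{-2}\rho^{-3}$.

For an infinite sequence, apply this to $I_{-n},\dots,I_n$ with $t_0=0$, and let $n\to\infty$ along a subsequence, using the compactness of $\sD$.
\end{proof}

\section{Technical estimates on analytic potentials}\label{sec:pot}

Let $\Phi_H$ be the flow map of $H$ from time $-m$ to time $m$. Fix an integer $N\geq1$. A tuple of states $(\zeta_1,\dots,\zeta_N)$ is \emph{separated for $H$} if the $\zeta_i$ are the states at time $-m$ of crossing orbits of $H$ whose crossing points are at mutual distances at least $1/(20N)$ in $\T^2$. The next lemma says that finitely many potentials move such orbits independently.

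\begin{Lem}\label{lem:sub}
There are $\beta>0$ and $C^\infty$ potentials $\psi_1,\dots,\psi_D$, supported in $\{|y-\frac12|\leq r\}$, with the following property. Let $\|H_1\|_{C^3}\leq2\vep_0$ and $H_*=H_0+\tilde H_1$. Let $(\zeta_i)$ be $\beta$-close to a tuple which is separated for $H_*$. Let $\varphi_1,\dots,\varphi_D$ be potentials with $\|\varphi_k-\psi_k\|_{C^2}\leq\beta$, and put $V_\xi=\sum\xi_k\varphi_k$. If $0<d\leq\beta$ and $\xi$ is uniformly distributed in $[-d,d]^D$, then for every Borel set $Y\subset(\T^2\times\R^2)^N$,
$$\mathbb P\Big\{\big(\Phi_{H_*+V_\xi}(\zeta_i)\big)_{i=1}^N\in Y\Big\}\leq Cd^{-4N}\vol(Y).$$
\end{Lem}

\begin{proof}
Let $\Omega$ be the set of pairs $(H_1,(\zeta_i))$, where $H_1$ lies in the $C^2$ closure of the ball $\{\|H_1\|_{C^3}\leq2\vep_0\}$ and $(\zeta_i)$ is separated for $H_*$. With the $C^2$ topology on $H_1$, the set $\Omega$ is compact.

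Fix a point of $\Omega$, and let $\gamma_i$ be the projections of its $N$ orbits. We claim that the linear map
$$\psi\longmapsto\Big(\frac{d}{d\vep}\Big|_{\vep=0}\Phi_{H_*+\vep\psi}(\zeta_i)\Big)_{i=1}^N\in\R^{4N},$$
defined on smooth potentials supported in $\{|y-\frac12|<r\}$, is onto. The linearized flow is symplectic. So, by variation of constants, a nonzero covector annihilating the image gives solutions $(J_i,J_i')$ of the linearized equations along the orbits, not all zero, with
$$\sum_{i=1}^N\int_{-m}^m\partial_q\psi(\gamma_i(t),t)\cdot J_i(t)\,dt=0 .$$
Here $J_i$ and $J_i'$ are the variations of $q$ and $p$. By approximation the identity holds for $C^1$ potentials with the same support condition.

Let $\tau_i$ be the crossing time of $\gamma_i$. By \eqref{eq:cross} and separation, a small neighborhood of $(\gamma_i(\tau_i),\tau_i)$ in $\T^2\times\T$ is visited only by $\gamma_i$, and only at times near $\tau_i$. Take $\psi$ supported there and equal to $\chi(t)J_i(t)\cdot(q-\gamma_i(t))$ near $\gamma_i$, where $\chi\geq0$ is a bump function with $\chi(\tau_i)>0$. We obtain $J_i=0$ near $\tau_i$. Since $\partial_{pp}H_*$ is invertible, $J_i'=0$ there as well. So all these solutions vanish, which proves the claim.

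The derivative of the flow depends continuously on the initial state, and on the Hamiltonian and the potentials in the $C^2$ topology. By compactness, finitely many potentials $\psi_1,\dots,\psi_D$ give a surjective derivative at every point of $\Omega$. Again by compactness, if $\beta$ is small and the data are as in the statement, there are $4N$ coordinates of $\xi$ with the following property. On the whole cube, the derivative of $\xi\mapsto(\Phi_{H_*+V_\xi}(\zeta_i))_i$ in these coordinates differs by at most $1/(2\|\Lambda^{-1}\|)$ from an invertible matrix $\Lambda$, taken from a fixed finite list. When the other coordinates are frozen, the map is therefore injective, with Jacobian bounded below. Fubini's theorem gives the estimate.
\end{proof}

The $\psi_k$ are not analytic. We replace them by trigonometric polynomials which are very small near the cylinder. For a potential $V$ with Fourier coefficients $\hat V_k$, put $|V|_A=\sum_{k\in\Z^3}|\hat V_k|e^{A|k|}$. Since $(n!)^\alpha\geq n!$, the Gevrey norm of the $k$-th harmonic is at most $e^{2\pi\bL^\alpha|k|}$. Thus
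\begin{equation}\label{eq:norms}
\|V\|_{\alpha,\bL}\leq|V|_A\qquad\text{if } A\geq2\pi\bL^\alpha .
\end{equation}

\begin{Lem}\label{lem:approx}
Let $\psi$ be a $C^\infty$ potential supported in $\{|y-\frac12|\leq r\}$. For small $\delta$ there are real trigonometric polynomials $\psi^\delta$, of degree at most $\log(1/\delta)$ in each variable, such that $\psi^\delta\to\psi$ in $C^3$ as $\delta\to0$, and
$$|\psi^\delta|_A\leq C_\psi\,\delta^{-1/200},\qquad\|\psi^\delta\|_{C^1(S\times\T)}\leq C_\psi\,\delta^7\log(1/\delta).$$
\end{Lem}

\begin{proof}
Let $n=\lfloor\log(1/\delta)/(600A)\rfloor$. Convolve $\psi$, in each of its three variables, with the de la Vall\'ee Poussin kernel $k_n(z)=\cos^{2n}(\pi z)\big/\int_0^1\cos^{2n}(\pi z')\,dz'$. This is an approximate identity of degree $n$, and the denominator is $4^{-n}\binom{2n}n\geq1/(2n+1)$. Convolution does not increase Fourier coefficients, so $|\psi^\delta|_A\leq C_\psi e^{3An}\leq C_\psi\delta^{-1/200}$. If $|y|\leq2r$ and $|y'-\frac12|\leq r$, then \eqref{eq:r} gives
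$$k_n(y-y')\leq(2n+1)(3\pi r)^{2n}\leq(2n+1)e^{4200A}\delta^7 .$$
This bounds $\psi^\delta$ and its first derivatives on $S\times\T$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Splitting with high probability}
We call $f\in C^2(\sD)$ \emph{$\delta$-good} if $\cT(f+W)\leq\delta^{-11}$ whenever $\|W\|_{C^2}\leq\delta^{13/2}$. Since $\sD$ is compact, one can pass to the limit in orbits and visiting times. So the sets $\{\cT\leq T\}$ are closed in $C^2(\sD)$, and so is the set of $\delta$-good functions.

\begin{Pro}\label{pro:key}
Let $A\geq1$, and let $\vep_0$ be as in Section \ref{sub:const}. For every $N_0$ and all sufficiently small $\delta$ there is a random trigonometric polynomial $V(q,t)$, of degree at most $\log(1/\delta)$ in each variable, with $|V|_A\leq\delta$ and $\|V\|_{C^3}\leq\delta$, such that
$$\mathbb P\{H_1+V\text{ is not $\delta$-good}\}\leq\delta^{N_0}\qquad\text{for every $H_1$ with }\|H_1\|_{C^3}\leq2\vep_0 .$$
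\end{Pro}

\begin{proof}
Take an integer $N\geq20(N_0+27)$, and the potentials $\psi_k$ of Lemma \ref{lem:sub}. Put
$$d=\delta^{1.01},\qquad\rho=\delta^{2.1},\qquad\text{so that}\qquad\kappa=\delta^{6.3},\qquad\bar\rho\leq d .$$
Let $V=V_\xi=\sum\xi_k\psi_k^\delta$, with $\xi$ uniform in $[-d,d]^D$. Its law does not depend on $H_1$. For small $\delta$, Lemma \ref{lem:approx} gives the stated bounds on $V$, and also $\|V\|_{C^1(S\times\T)}\leq\delta^7$.

Fix $H_1$ and put $H_*=H_0+\tilde H_1$. For $\|W\|_{C^2}\leq\delta^{13/2}$, the Hamiltonian $H=H_*+V_\xi+\tilde W$ belongs to $\cH$ and satisfies
\begin{equation}\label{eq:close}
\|H-H_*\|_{C^1(S\times\R^2\times\T)}\leq\kappa .
\end{equation}
Call $\xi$ \emph{bad} if some such $H$ is not $\rho$-split. If $\xi$ is not bad, then $H_1+V_\xi$ is $\delta$-good by Theorem \ref{thm:mech}, because $C\rho^{-5}=C\delta^{-10.5}$. It remains to bound the measure of the bad set. Let $\xi$ be bad, and let $H$, $c$, $c'$ violate the condition in Definition \ref{def:pass}.

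\textbf{Step 1: passages give rays.} Choose $c_*\in\kappa\Z\cap[-R,R]$ and $a_*\in\kappa\Z$ with
$$|c-c_*|\leq\kappa,\qquad(K+2)\kappa\leq a_*-a(c)\leq(K+3)\kappa .$$
By \eqref{eq:close}, we have $0\leq L^*-(L_c+\kappa)\leq(2K+3)\kappa$ along admissible curves. Choose a label $(c_*',a_*')$ for $c'$ in the same way. Let $X^-$ be the set of Definition \ref{def:ray} for the first label, and $X^+$ the one for the second. As $a(c)$ is bounded, the pair of labels belongs to a fixed list with at most $C\kappa^{-4}$ entries.

Consider a passage at $(x,\tau)$, translated so that $\tau\in[0,1)$. By Lemma \ref{lem:loc}(1), its orbit lies in $\cN$ during $[-m-\ell,-m]$. The function $w$ in \eqref{eq:cdef} is dominated for $L^*$, and the defect of this piece is at most
$$6\kappa\ell+(2K+3)\kappa\ell\leq(4K+18)\rho^2 .$$
So the state $\zeta^-$ of the passage at time $-m$ lies in $X^-$. Likewise its state $\zeta^+$ at time $m$ lies in $X^+$. The momentum jumps by at most $\rho$, and $\|\tilde W\|_{C^2}\leq\kappa$. Hence
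\begin{equation}\label{eq:hit}
|\Phi_{H_*+V_\xi}(\zeta^-)-\zeta^+|\leq C\rho .
\end{equation}

\textbf{Step 2: on average, few tuples are sent near $X^+$.} For each pair of labels, use Proposition \ref{pro:cover} to fix a set $\Sigma\subset X^-$ of at most $C\rho^{-2}$ points which is $C\bar\rho$-dense in $X^-$. Let $Y$ be the $C_3\bar\rho$-neighborhood of $X^+$, where $C_3$ is a large constant. Let $n(\xi)$ be the number of tuples $(\zeta_i)\in\Sigma^N$ which are $\beta$-close to a tuple separated for $H_*$, and satisfy $\Phi_{H_*+V_\xi}(\zeta_i)\in Y$ for all $i$.

For fixed $\zeta$, the point $\Phi_{H_*+V_\xi}(\zeta)$ stays in a ball of radius $Cd$. By Proposition \ref{pro:cover}, the part of $Y$ in this ball has volume at most $C(d/\rho)^2\bar\rho^4$. Lemma \ref{lem:sub} therefore gives
\begin{equation}\label{eq:mean}
\mathbb E\,n(\xi)\leq C\big(\rho^{-2}\cdot d^{-4}\cdot d^2\rho^{-2}\bar\rho^4\big)^N=C\big(\bar\rho^4\rho^{-4}d^{-2}\big)^N .
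\end{equation}

\textbf{Step 3: a bad parameter sends many tuples near $X^+$.} We return to the bad $\xi$ and its labels. The $\rho$-neighborhood of $Z(c,c')$ has a component $O$ of diameter at least $\frac14$. Fix $z_0\in O$. By connectedness, $O$ has points at every distance in $[0,\frac19]$ from $z_0$. For $i=1,\dots,N$, take such points at distances in $[\frac{2i-1}{18N},\frac{2i}{18N}]$, spaced by $(C_4+3)\bar\rho$, where $C_4$ is a large constant. Replace each of them by a point of $Z(c,c')$ within $\rho$.

We obtain $N$ groups, each with at least $1/(C\bar\rho)$ points. Two points of one group are more than $C_4\bar\rho$ apart, and points of different groups are at least $1/(20N)$ apart. All the points are within $\frac18$ of $z_0$, so these distances are the same in $\T^2$.

To each point attach a passage, its state $\zeta^-$, and a point $\zeta\in\Sigma$ within $C\bar\rho$ of $\zeta^-$. By \eqref{eq:hit}, $\Phi_{H_*+V_\xi}(\zeta)\in Y$ if $C_3$ is large. By Lemma \ref{lem:loc}(2), the orbit of $H$ through $\zeta^-$ is a crossing orbit, whose crossing point is the given point. Crossing points depend in a Lipschitz way on $\zeta^-$. So, for large $C_4$, different points of a group receive different $\zeta$.

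Now pick one point from each group. The orbits of $H_*$ with the same crossing points and the same momenta $p^-$ define a tuple separated for $H_*$. Since $\|H-H_*\|_{C^2}\leq C\delta$, this tuple is within $C\delta\leq\beta$ of the chosen tuple in $\Sigma^N$. Every choice is therefore counted, and $n(\xi)\geq\bar\rho^{-N}/C$.

\textbf{Step 4: conclusion.} We apply Markov's inequality to \eqref{eq:mean} and sum over the labels. The bad set lies in a set of probability at most
$$C\kappa^{-4}\big(\bar\rho^5\rho^{-4}d^{-2}\big)^N=C\delta^{-25.2}\big(\delta^{2.1\cdot0.995-2.02}\big)^N\leq C\delta^{N/20-26}.$$
This is at most $\delta^{N_0}$ for small $\delta$. All constants are independent of $H_1$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main}, \ref{thm:codim} and \ref{thm:gauss}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{pro:key} with $A=\max\{1,2\pi\bL^\alpha\}$ and $N_0=N+1$. Choose a point of $\cK$ in each covering ball which meets $\cK$. With probability at least $1-\delta$, the addition of $V$ makes all these points $\delta$-good. Fix such a $V$. By \eqref{eq:norms}, $\|V\|_{\alpha,\bL}\leq\delta$. For $H_1\in\cK$ and $\|W\|_{C^2}\leq\delta^7$, the function $H_1+W$ is within $3\delta^7\leq\delta^{13/2}$ of a chosen point. Hence $\cT(H_1+V+W)\leq\delta^{-11}$.
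\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
\textbf{Openness.} The set $\fS$ is open by definition, and $Q$ is compact.

\textbf{Density.} Let $F:Q\to\fB$ be continuous. Using a partition of unity, approximate $F$ uniformly by a map $F'$ with values in the convex hull $\cK$ of finitely many values of $F$. The set $\cK$ is a compact finite-dimensional subset of $\fB$. So it satisfies the hypothesis of Theorem \ref{thm:main} for some $N$ and all small $\delta$. For small $\delta$, the map $F'+V$ takes its values in $\fS$ and is $\delta$-close to $F'$.

\textbf{Homotopy groups.} Since $\fB$ is convex, a continuous map from a sphere of dimension $n\geq0$ into $\fS$ extends to a map of the ball into $\fB$. Approximate the extension by a map into $\fS$. If the approximation is close enough, the linear homotopy between the two boundary maps stays in the open set $\fS$. Hence the original map extends to the ball within $\fS$.
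\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Let $\mathcal E_\delta$ be the set of functions $f$ with $\|f\|_{C^3}\leq\frac32\vep_0$ which are not $\delta$-good. Let $\delta\leq\vep\leq1$ with $\delta$ small. Take $V$ from Proposition \ref{pro:key} with $N_0=2N$, independent of $G$. Conditioning on $G$, we get
$$\mathbb P\{H_1+\vep G+V\in\mathcal E_\delta\}\leq\delta^{2N},$$
because this event forces $\|H_1+\vep G\|_{C^3}\leq2\vep_0$.

For fixed $V$, adding $V$ to $\vep G$ translates the Gaussian vector $g=(g_k,g_k')$ by a finitely supported vector $h$, with $\|h\|_{\ell^2}\leq|V|_A/\vep\leq1$. For any measurable set $B$, the Cauchy--Schwarz inequality gives
$$\mathbb P\{g\in B\}=\mathbb E\big[\mathbf 1_B(g+h)\,e^{-\langle h,g\rangle-\|h\|^2/2}\big]\leq e^{\|h\|^2/2}\,\mathbb P\{g+h\in B\}^{1/2}.$$
Squaring and averaging over $V$, we obtain
\begin{equation}\label{eq:gauss}
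\mathbb P\{H_1+\vep G\in\mathcal E_\delta\}\leq2\delta^N .
\end{equation}
This proves (1) for small $\delta$. The other values of $\delta$ are absorbed in $C_N$.

For (2), apply \eqref{eq:gauss} with $N=9$ to $\delta=2^{-i}$ and to the at most $\delta^{-8}$ values $\vep'\in\delta^8\Z\cap[\delta,1]$. By the Borel--Cantelli lemma, almost surely there is $i_0$ such that none of these events occurs for $i\geq i_0$. Increase $i_0$ so that $\delta^8\|G\|_{C^3}\leq\min\{\delta^{13/2},\vep_0/2\}$ for $i\geq i_0$.

Let $\vep\in(0,1]$ with $H_1+\vep G\in\cB$. Take the least $i\geq i_0$ with $\delta=2^{-i}\leq\vep$, and a grid point $\vep'$ within $\delta^8$ of $\vep$. Then $H_1+\vep'G$ has $C^3$ norm at most $\frac32\vep_0$, so it is $\delta$-good. Hence
$$\cT(H_1+\vep G)\leq\delta^{-11}\leq\max\{2^{11i_0},(2/\vep)^{11}\},$$
which proves (2).
\end{proof}

\end{document}
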